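# Comparison principle and convergence of minimizing movements for horizontal mean curvature flow in the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cesaroni, Novaga and Pozzi proved that the minimizing movement scheme for horizontal mean curvature flow in the first Heisenberg group has subsequential limits. They left open whether these limits are unique and whether they agree with the smooth flow or the level-set flow. We prove both consistency statements, with characteristic points allowed. We also prove uniqueness and convergence of the whole family when there is no fattening, in particular for generic and for strictly starshaped data. The main step is a comparison principle for semicontinuous viscosity sub- and supersolutions without any symmetry assumption.

## 1. Introduction

### 1.1 Setting

Write points of $\mathbb H=\mathbb R^2\times\mathbb R$ as $p=(x,z)$. Put $Jx=(-x_2,x_1)$ and $x\wedge y=Jx\cdot y$. The group law and the dilations are
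$$(x,z)(y,z')=(x+y,\;z+z'+\tfrac12x\wedge y),\qquad \delta_\lambda(x,z)=(\lambda x,\lambda^2z).$$
The horizontal gradient is $\nabla_H\phi=(X_1\phi,X_2\phi)=D_x\phi+\frac12\phi_zJx$, and $\nabla_H^2\phi$ is the symmetric part of $(X_iX_j\phi)$. The symbols $D$ and $|\cdot|$ denote Euclidean derivatives and norms; for a set, $|\cdot|$ is Lebesgue measure. Define
$$F(\xi,M)=\frac{MJ\xi\cdot J\xi}{|\xi|^2}\quad(\xi\ne0),\qquad F(0,M)=\lambda_{\max}(M),\qquad \mathcal F[\phi]=F(\nabla_H\phi,\nabla_H^2\phi).$$
The function $F$ is upper semicontinuous. Where $\nabla_H\phi\neq0$ we have $\mathcal F[\phi]=|\nabla_H\phi|\operatorname{div}_H(\nabla_H\phi/|\nabla_H\phi|)$. The level-set equation of the flow is
$$u_t=\mathcal F[u].\tag{1.1}$$

A locally bounded upper semicontinuous function $u$ is a *subsolution* if $\phi_t\le\mathcal F[\phi]$ at every local maximum of $u-\phi$, for every smooth $\phi$. A function $v$ is a *supersolution* if $-v$ is a subsolution. A *solution* is both. This is the usual definition by semicontinuous envelopes [FLM, Definition 3.1].

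Let $P$ be the horizontal perimeter. Let $d_E=\operatorname{dist}(\cdot,E)-\operatorname{dist}(\cdot,E^c)$ be the signed Carnot–Carathéodory distance. A *discrete flow* with time step $h$, starting from a bounded set $E$, is a sequence with $E_h^0=E$ in which $E_h^{n+1}$ is any minimizer of
$$G\longmapsto P(G)+\frac1h\int_Gd_{E_h^n}\,dp.\tag{1.2}$$
Minimizers are identified with their sets of points of density one, and the successor of $\emptyset$ is $\emptyset$. We put $E_h(t)=E_h^{\lfloor t/h\rfloor}$.

### 1.2 Previous results

**The scheme.** Cesaroni, Novaga and Pozzi [CNP] adapted the scheme of [ATW, LS] to $\mathbb H$. For a bounded set $E$ of finite perimeter, with the maximal or the minimal choice of minimizers, they proved
$$|E_h(t)\triangle E_h(t')|\le C(P(E))\,|t-t'|^{1/2}\qquad(h\le t,\quad h\le t'-t<1).\tag{1.3}$$
Their main theorem gives a sequence $h_i\to0$ along which $E_{h_i}(t)$ converges in $L^1$, for every $t>0$, to a $\frac12$-Hölder evolution $E(t)$, called a *flat flow*. They leave open its uniqueness and its consistency with smooth and viscosity solutions, and point to characteristic points as the obstacle.

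**The level-set equation.** Existence results are due to Capogna and Citti [CC] and to Dirr, Dragoni and von Renesse [DDR]. Bombardieri, Fogagnolo and Franceschi [BFF] recently constructed arrival-time solutions for certain mean-convex sets that are non-characteristic or axisymmetric. The comparison results are as follows.

- Capogna and Citti [CC] assume that the initial data are ordered along entire vertical lines, that is, $u(x,z,0)\le v(x,z',0)$ for all $z,z'$.
- Ferrari, Liu and Manfredi [FLM] assume that one of the two functions is axisymmetric. They state the general case as an open question.
- Baspinar and Citti [BC] state comparison in step-two groups for two continuous *solutions* that are constant outside a compact set. Their definition (Definition 2 in the arXiv version) prescribes the sub-Laplacian where the gradient vanishes. This is more restrictive than the usual definition: the shrinking-cylinder solution $|x|^2/2+t$ violates it on the axis.

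None of these results applies to the semicontinuous limits of a scheme with general data.

### 1.3 New results

**Theorem A (comparison).** *Let $\Omega\subset\mathbb H$ be open and $0<T<\infty$. Let $u$ and $-v$ be bounded and upper semicontinuous on $\overline\Omega\times[0,T)$ and subsolutions in $\Omega\times(0,T)$, with $u(\cdot,0)\le v(\cdot,0)$. Assume one of the following:*

1. *$\Omega$ is bounded and $u\le v$ on $\partial\Omega\times[0,T)$;*
2. *$\Omega=\mathbb H$ and $\limsup_{|p|\to\infty}u(p,0)\le\liminf_{|p|\to\infty}v(p,0)$.*

*Then $u\le v$. Moreover, every continuous $u_0$ that is constant outside a compact set is the initial value of exactly one bounded solution $u\in C(\mathbb H\times[0,\infty))$.*

Call $u_0$ *admissible* for a bounded set $E$ if it is continuous, equals a negative constant outside a compact set, and satisfies $\{u_0>0\}\subset E\subset\{u_0\ge0\}$. An example is $\max(-d_E,-1)$. We say that $E$ *does not fatten* if, for some admissible $u_0$, the zero set of the corresponding solution is Lebesgue-null in space-time.

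**Theorem B (convergence).** *Let $E$ be bounded, let $u_0$ be admissible for $E$, and let $u$ be the corresponding solution.*

1. *Let $K_\pm\subset\{\pm u>0\}$ be compact subsets of $\mathbb H\times[0,\infty)$. For all small $h$, every discrete flow from $E$ satisfies $p\in E_h(t)$ for $(p,t)\in K_+$ and $p\notin E_h(t)$ for $(p,t)\in K_-$.*
2. *Every flat flow satisfies $\{u(\cdot,t)>0\}\subset E(t)\subset\{u(\cdot,t)\ge0\}$ up to null sets, for all $t>0$. If $|\{u(\cdot,t)=0\}|=0$, then $E_h(t)\to\{u(\cdot,t)>0\}$ in $L^1$ as $h\to0$, for any choice of minimizers.*
3. *If $E$ has finite perimeter and does not fatten, then its flat flow is unique. The convergence in the theorem of [CNP] then holds at every $t>0$ without passing to a subsequence.*
4. *The following sets do not fatten:*
   - *every bounded $E$ with $\overline E\subset\operatorname{int}\delta_\lambda E$ for all $\lambda>1$;*
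   - *every $E$ with $\{v_0>c\}\subset E\subset\{v_0\ge c\}$, for any given $v_0\in C_c(\mathbb H)$ and all but countably many $c>0$.*

The first class in (4) contains the Pansu, Korányi and Carnot–Carathéodory balls centred at the origin, and the whole class $\mathcal B$ of [CNP].

**Theorem C (smooth flows).** *Let $\varphi,\varphi_t,D_p\varphi,D_p^2\varphi$ be continuous on $\mathbb H\times[0,T]$, with $\{\varphi\ge0\}$ compact and $D_p\varphi\ne0$ on $\Gamma=\{\varphi=0\}$. Assume that $\varphi_t=\mathcal F[\varphi]$ at those points of $\Gamma$ where $\nabla_H\varphi\ne0$. Put $E_t=\{\varphi(\cdot,t)>0\}$.*

*Then, for any discrete flows from $E_0$, we have $E_h(t)\to E_t$ in $L^1$ and $\partial E_h(t)\to\partial E_t$ in Hausdorff distance as $h\to0$, locally uniformly in $t\in[0,T)$.*

Nothing is assumed about the characteristic set in Theorem C.

**Method.** As observed in [FLM], doubling variables with a function of $pq^{-1}$ works except at characteristic contacts. We reduce that case to two graphs and study the vertical gap $k$ between them as a function of a horizontal left translation $a$. The characteristic set of a semiconvex graph is null. By the area formula, this forces $\det D_a^2k=-\frac14$ at almost every translation with characteristic contact. This is exactly the determinant of the stationary saddles with a line of characteristic points, and a logarithmic barrier shows that such a saddle cannot be crossed at positive speed.

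The argument uses that the horizontal layer has dimension two. We make no claim for other groups, or about uniqueness of flat flows when fattening occurs.

## 2. Preliminaries

For $e\in\mathbb R^2$, the curve $r\mapsto p\,(re,0)$ is a Euclidean straight line. The first and second derivatives of $\phi$ along it are $\nabla_H\phi\cdot e$ and $\nabla_H^2\phi\,e\cdot e$.

Subsolutions are preserved by left translations, time translations, the parabolic dilations $(p,t)\mapsto(\delta_\lambda p,\lambda^2t)$, and the automorphisms $(x,z)\mapsto(Rx,(\det R)z)$ with $R\in O(2)$. They are also preserved by upper half-relaxed limits [CIL, §6].

Call a relatively closed space-time set $A$ a *weak flow* if $\chi_A$ is a subsolution (compare [I]). Equivalently,
$$\phi_t\le\mathcal F[\phi]\quad\text{at every local minimum of }\phi|_A,\text{ for every smooth }\phi.$$
For a relatively closed $A\subset\mathbb H\times[0,T)$ we require this only at positive times. We write $A_t$ for the time slices.

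If $u$ is a subsolution, then every set $\{u\ge c\}$ is a weak flow. Indeed, $F(\lambda\xi,\lambda M+\mu\,\xi\otimes\xi)=\lambda F(\xi,M)$ for $\lambda>0$. Hence $\theta\circ u$ is a subsolution for smooth $\theta$ with $\theta'>0$, and $\chi_{\{u\ge c\}}$ is an upper half-relaxed limit of such functions.

We use the explicit solution of [FLM],
$$w(x,z,t)=|x|^4+16z^2+12t|x|^2+12t^2.$$
It satisfies $\nabla_H^2w=(12|x|^2+24t)I=w_tI$.

**Lemma 2.1.** *If $A\subset\mathbb H\times[0,T)$ is a weak flow, $T<\infty$, and $A_0$ is bounded, then $A$ is bounded.*

*Proof.* Let $(p_0,t_0)\in A$. The function $\phi=w(p_0^{-1}p,t)+(T-t_0)/(T-t)$ attains its minimum on $A$. Since $\phi_t>\mathcal F[\phi]$ everywhere, the minimum is attained at a point $(q,0)$. Thus $q\in A_0$ and $w(p_0^{-1}q,0)\le12T^2+1$, which bounds $p_0$. ∎

## 3. The comparison principle

Let $u$ be a subsolution, $v$ a supersolution, and $\Phi=\Phi(a,c,t,s)$ a smooth function, where $(a,c)\in\mathbb H$. We study local maxima of
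$$u(p,t)-v(q,s)-\Phi(pq^{-1},t,s).\tag{3.1}$$
Throughout, $p=(x,z)$ and $q=(y,z')$, so that $pq^{-1}=(x-y,\;z-z'-\frac12x\wedge y)$.

### 3.1 Non-characteristic contact

This case is standard.

**Lemma 3.1.** *At a local maximum of (3.1) where $\xi:=D_a\Phi+\frac12\Phi_cJ(x+y)\ne0$, we have $\Phi_t+\Phi_s\le0$.*

*Proof.* The function $\Theta(p,t,q,s)=\Phi(pq^{-1},t,s)$ is constant along each straight line $r\mapsto(p\,(re,0),t,q\,(re,0),s)$, and $\nabla_H^p\Theta=-\nabla_H^q\Theta=\xi$. Take $e=J\xi/|\xi|$, and let $(\ell,\ell')\in\mathbb R^4\times\mathbb R^4$ be the velocity of this line. Then $D^2\Theta(\ell,\ell')\cdot(\ell,\ell')=0$.

For $\varepsilon>0$, the theorem on sums [CIL, Theorem 3.2] gives symmetric matrices $S,S'$ with
$$(D_{p,t}\Theta,S)\in\overline J^{2,+}u(p,t),\qquad(-D_{q,s}\Theta,S')\in\overline J^{2,-}v(q,s),$$
and $\operatorname{diag}(S,-S')\le D^2\Theta+\varepsilon(D^2\Theta)^2$. Since $\xi\ne0$, the viscosity inequalities read $\Phi_t\le S\ell\cdot\ell$ and $-\Phi_s\ge S'\ell'\cdot\ell'$. Hence $\Phi_t+\Phi_s\le\varepsilon|D^2\Theta(\ell,\ell')|^2$. Let $\varepsilon\to0$. ∎

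### 3.2 Graphs

Call $f(x,t)$ a *graph subsolution* if $f(x,t)-z$ is a subsolution, and define graph supersolutions likewise. Put $N\varphi=D_x\varphi-\frac12Jx$. A locally bounded upper semicontinuous $f$ is a graph subsolution if and only if
$$\varphi_t\le F(N\varphi,D_x^2\varphi)\quad\text{at every local maximum of }f-\varphi,\text{ for every smooth }\varphi.\tag{3.2}$$
For necessity, test with $\varphi-z$. For sufficiency, suppose that $f-z-\phi$ has a local maximum at $(x_0,z_0,t_0)$, and take
$$\varphi(x,t)=\phi(x,z_0+\tfrac12x_0\wedge x,t)+\tfrac12x_0\wedge x.$$
Then $f-\varphi$ has a local maximum at $(x_0,t_0)$, where $N\varphi=\nabla_H\phi$ and $D_x^2\varphi=\nabla_H^2\phi$.

Graph sub- and supersolutions are preserved by rotations, by the scalings $f\mapsto\rho^{-2}f(\rho x,\rho^2t)$, and by the translations
$$f\longmapsto f(x-b,t-\tau)+\tfrac12b\wedge x+\text{const}.\tag{3.3}$$
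If $R$ is a reflection, the map $g\mapsto-g(Rx,t)$ exchanges the two classes.

**Lemma 3.2 (saddle barrier).** *Let $M$ be symmetric with $\det M=-\frac14$. If a graph subsolution satisfies*
$$f(x_0+x,t_0+t)\le f(x_0,t_0)+\tfrac12Jx_0\cdot x+\tfrac12Mx\cdot x+\alpha t+o(|x|^2+|t|),$$
*then $\alpha\le0$. If a graph supersolution satisfies the reverse inequality, then $\alpha\ge0$.*

*Proof.* The second statement follows from the first by reflection. By (3.3) we may assume $x_0=0$, $t_0=0$ and $f(0,0)=0$. We have $\det(M-\frac12J)=\det M+\frac14=0$. After a rotation, $Me_1=\frac12Je_1$. This means
$$\tfrac12Mx\cdot x=\tfrac12x_1x_2+\tfrac\beta2x_2^2\qquad\text{for some }\beta\in\mathbb R.$$

Fix $\delta>0$. Since $\int_1^\infty dr/r=\infty$, there is a smooth even function $m$ such that $m=-1/\delta$ on $[-1,1]$, $m=\beta$ outside a bounded interval, and $|rm'(r)|\le\delta$ everywhere. Put
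$$\psi(x)=\tfrac12x_1x_2+\int_0^{x_2}r\,m(r)\,dr.$$
Then $C_0:=\sup|\psi-\frac12Mx\cdot x|$ is finite. With $m=m(x_2)$,
$$N\psi=x_2\,(1,m),\qquad D^2\psi=\begin{pmatrix}0&\frac12\\[2pt]\frac12&m+x_2m'\end{pmatrix}.$$
For $|x_2|\le1$,
$$\lambda_{\max}(D^2\psi)=\tfrac12\big(\sqrt{\delta^{-2}+1}-\delta^{-1}\big)\le\delta.$$
For $|x_2|\ge1$ we have $|N\psi|\ge1$ and
$$F(N\psi,D^2\psi)=\frac{x_2m'}{1+m^2}\le\delta.$$
Since $D^2\psi$ is bounded, there is a constant $C_\delta$ such that, on all of $\mathbb R^2$,
$$F(N\psi+\eta,D^2\psi+S)\le\delta+C_\delta(|\eta|+\|S\|)\qquad\text{whenever }|\eta|\le\tfrac12.\tag{3.4}$$

Let $0<\varepsilon<\frac12$, and choose $L$ with $\varepsilon L>C_0+2$. For small $\rho$, the graph subsolution $f_\rho=\rho^{-2}f(\rho x,\rho^2t)$ satisfies $f_\rho\le\frac12Mx\cdot x+\alpha t+1$ on the ball $|(x,t)|\le L$. Hence
$$f_\rho-\psi-\alpha t-\varepsilon\sqrt{1+|x|^2+t^2}$$
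is less than $-1$ on the boundary of this ball. It equals $-\varepsilon$ at the origin, so it has an interior maximum. There (3.2) and (3.4) give $\alpha-\varepsilon\le\delta+2C_\delta\varepsilon$. Let $\varepsilon\to0$ and then $\delta\to0$. ∎

We use Alexandrov's theorem in the following form [V, Theorem 14.25]. At almost every point, a semiconvex function has a second-order Taylor expansion with symmetric Hessian. At such a point its gradient, restricted to the points where it exists, is differentiable with that Hessian as differential. We call these *Alexandrov points*.

**Lemma 3.3 (monotonicity of the gap).** *Let $f$ be a semiconvex graph subsolution and $g$ a semiconcave graph supersolution. Let $Y\subset\mathbb R^2$ and $Z\subset\mathbb R^4$ be open balls. Suppose that for each $(a,t,s)\in Z$ the maximum*
$$k(a,t,s)=\max_{y\in\overline Y}\big[f(y+a,t)-g(y,s)-\tfrac12a\wedge y\big]\tag{3.5}$$
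*is defined and is attained in $Y$. Then $k_t+k_s\le0$ almost everywhere in $Z$.*

*Proof.* The function $k$ is semiconvex, being a supremum of uniformly semiconvex functions. Let $Z'$ be its set of Alexandrov points, and write $M=D_a^2k$ on $Z'$.

*Step 1: a null set.* The Borel set
$$\Sigma=\{(x,t,s):\ D_xf(x,t)\text{ exists and equals }\tfrac12Jx\}\subset\mathbb R^4$$
is null. Otherwise, by Fubini's theorem, some slice with $(t,s)$ fixed would contain a density point that is also an Alexandrov point of $f(\cdot,t)$. At that point $D_x^2f=\frac12J$, which is not symmetric.

*Step 2: the area formula.* Define $\Pi:Z'\to\mathbb R^4$ by
$$\Pi(a,t,s)=\big(\tfrac12a-JD_ak(a,t,s),\,t,\,s\big).$$
This map is differentiable relative to $Z'$. Since $\operatorname{tr}(JM)=0$,
$$\det D\Pi=\det(\tfrac12I-JM)=\tfrac14+\det M.$$
The set $Z'$ is a countable union of measurable sets on which $\Pi$ is Lipschitz [Fe, 3.1.8]. By the area formula, $\det D\Pi=0$ almost everywhere on the preimage of a null set. After removing a null set from $Z'$, we therefore have
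$$\det M=-\tfrac14\qquad\text{on }\Pi^{-1}(\Sigma).\tag{3.6}$$

*Step 3: the two kinds of contact.* Fix $(a,t,s)\in Z'$ and a maximizer $y\in Y$, and put $x=y+a$. For $(x',y',t',s')$ near $(x,y,t,s)$,
$$f(x',t')-g(y',s')-\tfrac12x'\wedge y'\le k(x'-y',t',s'),\tag{3.7}$$
with equality at $(x,y,t,s)$.

Suppose first that $D_ak\ne\frac12J(x+y)$. Let $\phi$ be a quadratic polynomial touching $k$ from above at $(a,t,s)$. Lemma 3.1, applied to $u=f-z$, $v=g-z'$ and $\Phi=\phi-c$, gives $k_t+k_s\le0$.

Suppose now that $D_ak=\frac12J(x+y)$. Freezing $(y',s')$ or $(x',t')$ in (3.7) gives, respectively,
$$f(x+e,t+\tau)\le f(x,t)+\tfrac12Jx\cdot e+\tfrac12Me\cdot e+k_t\tau+o(|e|^2+|\tau|),$$
$$g(y+e,s+\tau)\ge g(y,s)+\tfrac12Jy\cdot e-\tfrac12Me\cdot e-k_s\tau+o(|e|^2+|\tau|).$$
The first inequality and semiconvexity show that $D_xf(x,t)$ exists and equals $\frac12Jx$. Also $x=\frac12a-JD_ak$. Thus $\Pi(a,t,s)=(x,t,s)\in\Sigma$, and (3.6) gives $\det M=\det(-M)=-\frac14$. Lemma 3.2 now yields $k_t\le0$ and $k_s\le0$. ∎

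**Proposition 3.4.** *Let $f$ be a graph subsolution, $g$ a graph supersolution, and $\phi(a,t,s)$ a smooth function. At every local maximum of*
$$\Psi=f(x,t)-g(y,s)-\tfrac12x\wedge y-\phi(x-y,t,s)$$
*we have $\phi_t+\phi_s\le0$.*

*Proof.* Use the coordinates $y$ and $\zeta=(a,t,s)$, where $a=x-y$. Let $(y_0,\zeta_0)$ be the maximum point. After adding $|\zeta-\zeta_0|^2$ to $\phi$, every nearby point with the same value of $\Psi$ is a local maximum with $\zeta=\zeta_0$.

The vector $D_a\phi(\zeta_0)-J(y+\frac12a_0)$ vanishes for only one $y$. So if the maximum is not strict, Lemma 3.1 applies at one of the maximum points, with $\Phi=\phi-c$, and gives the claim.

Assume that the maximum is strict. Take compact neighbourhoods $Q$ of $(x_0,t_0)$ and $Q'$ of $(y_0,s_0)$ in the domains of $f$ and $g$. Take balls $Y\ni y_0$ and $Z\ni\zeta_0$ so small that, on $\overline Y\times\overline Z$, the maximum is unique, $(y+a,t)\in\operatorname{int}Q$ and $(y,s)\in\operatorname{int}Q'$. We regularize by left translations, as in [W]:
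$$f^\varepsilon(x,t)=\max_{(x',t')\in Q}\Big[f(x',t')+\tfrac12x\wedge x'-\frac{|x-x'|^2+|t-t'|^2}{\varepsilon}\Big],$$
$$g_\varepsilon(y,s)=\min_{(y',s')\in Q'}\Big[g(y',s')+\tfrac12y\wedge y'+\frac{|y-y'|^2+|s-s'|^2}{\varepsilon}\Big].$$

The function $f^\varepsilon$ is semiconvex. On $Q$ we have $f^\varepsilon\ge f$, the maximizers lie within $O(\sqrt\varepsilon)$ of $(x,t)$, and the upper half-relaxed limit of $f^\varepsilon$ is $f$. Wherever a maximizer is interior to $Q$, the function $f^\varepsilon$ is touched from below by a translate (3.3) of $f$. Hence, for small $\varepsilon$, it is a graph subsolution on any given open set compactly contained in $\operatorname{int}Q$. The symmetric statements hold for $g_\varepsilon$.

Define $\Psi^\varepsilon$ and $k^\varepsilon$ by using $f^\varepsilon,g_\varepsilon$ in $\Psi$ and in (3.5). By strictness, all maximum points $(y_\varepsilon,\zeta_\varepsilon)$ of $\Psi^\varepsilon$ on $\overline Y\times\overline Z$ tend to $(y_0,\zeta_0)$. So, for small $\varepsilon$, all maximizers defining $k^\varepsilon(\zeta_\varepsilon)$ lie in $Y$. By compactness, the same holds for all $\zeta$ near $\zeta_\varepsilon$.

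By Lemma 3.3, the locally Lipschitz function $k^\varepsilon$ is nonincreasing in the direction $\partial_t+\partial_s$ near $\zeta_\varepsilon$. Since $k^\varepsilon-\phi$ has a local maximum at $\zeta_\varepsilon$, it follows that $(\phi_t+\phi_s)(\zeta_\varepsilon)\le0$. Let $\varepsilon\to0$. ∎

### 3.3 From graphs to general functions

**Proposition 3.5.** *At a local maximum of (3.1) where $(D_a\Phi,\Phi_c)\ne0$, we have $\Phi_t+\Phi_s\le0$.*

*Proof.* Mark the maximum point by the subscript $0$. If $\Phi_c=0$ there, Lemma 3.1 applies. Otherwise, using the automorphism $(x_1,x_2,z)\mapsto(x_1,-x_2,-z)$ if necessary, we may assume $\Phi_c<0$.

The sets $A=\{u\ge u(p_0,t_0)\}$ and $B=\{v\le v(q_0,s_0)\}$ are weak flows. For $(p,t)\in A$ and $(q,s)\in B$ near the base points, maximality gives $\Phi(pq^{-1},t,s)\ge\Phi(p_0q_0^{-1},t_0,s_0)$. By the implicit function theorem this means
$$z-z'\le\Lambda(x,y,t,s):=\tfrac12x\wedge y+\phi(x-y,t,s)\tag{3.8}$$
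for a smooth function $\phi$. At the base points equality holds, and $\phi_t+\phi_s=(\Phi_t+\Phi_s)/|\Phi_c|$.

Choose $r>0$ and neighbourhoods of $(x_0,t_0)$ and $(y_0,s_0)$ so that (3.8) is valid when $|z-z_0|\le2r$ and $|z'-z_0'|\le2r$. Shrink the neighbourhoods so that $|\Lambda-(z_0-z_0')|\le r/2$ on them. Define
$$f(x,t)=\max\big(\{z_0-r\}\cup\{z:\ |z-z_0|\le2r,\ (x,z,t)\in A\}\big),$$
$$g(y,s)=\min\big(\{z_0'+r\}\cup\{z':\ |z'-z_0'|\le2r,\ (y,z',s)\in B\}\big).$$
Then $f$ and $-g$ are upper semicontinuous. Using (3.8) with one of the two points equal to its base point, we obtain
$$f\le z_0+\tfrac r2,\qquad g\ge z_0'-\tfrac r2,\qquad f(x_0,t_0)=z_0,\qquad g(y_0,s_0)=z_0'.$$
It follows that $f-g\le\Lambda$, with equality at the base point. Indeed, if $f=z_0-r$ or $g=z_0'+r$, then $f-g\le z_0-z_0'-r/2\le\Lambda$. In the remaining case (3.8) applies.

We check that $f$ is a graph subsolution. Let $f-\varphi$ have a local maximum at $(x,t)$.

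- If $f(x,t)=z_0-r$, then $\varphi$ has a local minimum there, so (3.2) holds.
- Otherwise $(\varphi-z)|_A$ has a local minimum at $(x,f(x,t),t)$, and (3.2) holds because $A$ is a weak flow.

In the same way $g$ is a graph supersolution. Proposition 3.4 gives $\phi_t+\phi_s\le0$. ∎

### 3.4 Proof of Theorem A

*Case (1).* Suppose that $u>v$ somewhere. Choose $\eta>0$ such that $u-v-2\eta/(T-t)$ is positive somewhere. Maximize (3.1) over $(\overline\Omega\times[0,T))^2$ with
$$\Phi(\gamma,t,s)=\frac{|\gamma|^4+(t-s)^2}{\varepsilon}+\frac\eta{T-t}+\frac\eta{T-s},\qquad\gamma\in\mathbb H.$$
As $\varepsilon\to0$, the maximum points satisfy $pq^{-1}\to0$ and $t-s\to0$, and $t,s$ stay away from $T$. By semicontinuity, $u>v$ at each of their limit points. Hence, for small $\varepsilon$, both $(p,t)$ and $(q,s)$ lie in $\Omega\times(0,T)$.

If $p\ne q$, Proposition 3.5 gives $\Phi_t+\Phi_s\le0$. If $p=q$, all first and second spatial derivatives of $|pq^{-1}|^4$ vanish, so the definition of subsolution gives $\Phi_t\le0$ and $\Phi_s\le0$. Both conclusions contradict
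$$\Phi_t+\Phi_s=\eta(T-t)^{-2}+\eta(T-s)^{-2}>0.$$

*Case (2).* Choose a number $\ell$ between the two limits at infinity, and let $\varepsilon>0$. By Lemma 2.1, the sets $\{u\ge\ell+\varepsilon\}$ and $\{v\le\ell-\varepsilon\}$ are bounded. Case (1) on large balls gives $u\le v+2\varepsilon$. Let $\varepsilon\to0$.

*The initial value problem.* Uniqueness follows from case (2). For existence, take $q\in\mathbb H$ and $\varepsilon>0$. For large $C$, the solutions
$$u_0(q)\pm\big(\varepsilon+Cw(q^{-1}p,t)\big)$$
lie above and below $u_0(p)$, respectively, for all $t\geq0$. Perron's method ([CIL, §4], [CGG]), with these barriers and the constants $\pm\sup|u_0|$, gives a bounded function whose upper and lower semicontinuous envelopes are a subsolution and a supersolution. Both envelopes equal $u_0$ at $t=0$, so they coincide by case (2). ∎

Applying case (2) to $\chi_A$ and $1-\chi_B$ gives the following.

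**Corollary 3.6 (avoidance).** *If $A,B\subset\mathbb H\times[0,T)$ are weak flows, $A_0$ is compact and $A_0\cap B_0=\emptyset$, then $A\cap B=\emptyset$.*

## 4. Characteristic test functions can be discarded

The next lemma lets us avoid analysing the scheme at characteristic points. It strengthens the reductions of Barles–Georgelin type [BG] in [FLM, DS], which retain all test functions with $\nabla_H\phi=0$ and $\nabla_H^2\phi=0$.

**Lemma 4.1.** *Let $u$ be locally bounded and upper semicontinuous. Suppose that $\phi_t\le\mathcal F[\phi]$ holds at local maxima of $u-\phi$ in the following two cases:*

*(a) $\nabla_H\phi\ne0$ at the maximum point;*

*(b) $\phi$ depends only on $t$.*

*Then $u$ is a subsolution.*

*Proof.* Suppose that $\phi_t>\mathcal F[\phi]$ at a local maximum $(p_0,t_0)$ of $u-\phi$. We may assume that the maximum is strict on a compact neighbourhood $Q$. For $\gamma\in\mathbb H$ near $0$, put
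$$\phi^\gamma(p,t)=\phi(p\gamma,t),\qquad k(\gamma)=\max_Q\,(u-\phi^\gamma).$$
The function $k$ is Lipschitz. As $\gamma\to0$, the maximizers tend to $(p_0,t_0)$ and $\phi^\gamma\to\phi$ in $C^2(Q)$. Since $F$ is upper semicontinuous, there is a ball $U\ni0$ such that, for $\gamma\in U$, every maximizer is interior and satisfies $\phi_t^\gamma>\mathcal F[\phi^\gamma]$. By (a), $\nabla_H\phi^\gamma=0$ at every such maximizer.

Let $\widetilde X_1,\widetilde X_2$ be the right-invariant fields corresponding to $X_1,X_2$. If $k$ is differentiable at $\gamma\in U$ and $(p,t)$ is a maximizer, then
$$\widetilde X_ik(\gamma)=-\frac d{dr}\Big|_{r=0}\phi\big(p\,(re_i,0)\,\gamma,t\big)=-X_i\phi^\gamma(p,t)=0.$$
So $\widetilde X_1k=\widetilde X_2k=0$ in distributions. Since $[\widetilde X_1,\widetilde X_2]=-\partial_z$, the function $k$ is constant on $U$. Therefore
$$u(p,t)-\phi(p\gamma,t)\le u(p_0,t_0)-\phi(p_0,t_0)\qquad\text{for }(p,t)\in Q,\ \gamma\in U.$$

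Taking $\gamma=p^{-1}p_0$ shows that $u(p,t)-\phi(p_0,t)$ has a local maximum at $(p_0,t_0)$. By (b), $\phi_t(p_0,t_0)\le0$. Taking $(p,t)=(p_0,t_0)$ shows that $\phi(\cdot,t_0)$ has a local minimum at $p_0$, so $\mathcal F[\phi](p_0,t_0)\ge0$. This is a contradiction. ∎

The notions of subsolution in [CC] and [BC] imply (a) and (b), so Theorem A applies to them as well.

## 5. Convergence of the scheme

We use standard properties of the horizontal perimeter: locality, lower semicontinuity, compactness, submodularity and the Gauss–Green formula for smooth sets. See [CDPT] or [CNP, §3].

If $E_h^n$ is bounded and nonempty, the negative part of $d_{E_h^n}$ is integrable. A minimizer of (1.2) then exists by $L^1_{\rm loc}$ compactness and Fatou's lemma. It is bounded by Lemma 5.3 below, so the scheme is well defined.

To treat sets and their complements together, we make a definition. Let $\emptyset\ne E\ne\mathbb H$. Call $(E,G)$ an *$h$-step* if $P(G)<\infty$, every open set meeting $\overline G$ meets $G$ in positive measure, and
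$$P(G)+\frac1h\int_Sd_E\le P(G\setminus S)\qquad\text{for all bounded measurable }S\subset G.\tag{5.1}$$
We also count $(\emptyset,\emptyset)$ and $(\mathbb H,\mathbb H)$ as trivial $h$-steps. An *$h$-chain* is a sequence $(G^n)$ in which each pair $(G^n,G^{n+1})$ is an $h$-step.

A discrete flow is an $h$-chain. Its sequence of complements is one too, because $P(G^c)=P(G)$ and $d_{E^c}=-d_E$. Left translations preserve $h$-chains, and $\delta_\lambda$ maps $h$-chains to $\lambda^2h$-chains.

**Lemma 5.1 (calibration).** *Let $(E,G)$ be a nontrivial $h$-step and $U$ a bounded open set. Let $\Omega\subset U$ be open, with $\partial\Omega\cap U$ smooth and non-characteristic and $P(\Omega;U)<\infty$. Let $V\in C^\infty(U;\mathbb R^2)$ satisfy $|V|\le1$ and equal the horizontal outer unit normal on $\partial\Omega\cap U$. If $S=G\cap\Omega$ is compactly contained in $U$, then*
$$\int_S\Big(\frac{d_E}h-\operatorname{div}_HV\Big)\le0.$$

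*Proof.* Let $\eta\in C_c^\infty(U;[0,1])$ equal $1$ near $\overline S$. Then
$$P(\Omega\setminus G;U)\ge\int_{\Omega\setminus G}\operatorname{div}_H(\eta V)=\int\eta\,dP(\Omega;\cdot)-\int_S\operatorname{div}_HV.$$
Letting $\eta\uparrow1$ gives $P(\Omega\setminus G;U)\ge P(\Omega;U)-\int_S\operatorname{div}_HV$. Submodularity, applied to $G$ and $\Omega^c$, gives
$$P(G\setminus S;U)+P(\Omega\setminus G;U)\le P(G;U)+P(\Omega;U).$$
The sets $G$ and $G\setminus S$ agree outside a compact subset of $U$. Hence $P(G\setminus S)\le P(G)+\int_S\operatorname{div}_HV$. Now use (5.1). ∎

**Lemma 5.2.** *Let $(E,G)$ be an $h$-step and $\varphi$ a smooth function. If $\varphi|_{\overline G}$ has a local minimum at $p$ and $\nabla_H\varphi(p)\ne0$, then*
$$d_E(p)\le h\,\frac{\mathcal F[\varphi](p)}{|\nabla_H\varphi(p)|}.$$

*Proof.* The hypotheses exclude the trivial steps. Adding $|\cdot-p|^4$, we may assume that the minimum is strict. Let $U$ be a small ball around $p$. Apply Lemma 5.1 with $\Omega=U\cap\{\varphi<\varphi(p)+\varepsilon\}$ and $V=\nabla_H\varphi/|\nabla_H\varphi|$. The sets $S=G\cap\Omega$ have positive measure and shrink to $p$ as $\varepsilon\to0$. Divide by $|S|$ and pass to the limit. ∎

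**Lemma 5.3 (propagation).** *There is an absolute constant $C$ such that every $h$-chain satisfies*
$$\operatorname{dist}(p,G^n)\le C\sqrt{mh}\qquad\text{for all }p\in\overline{G^{n+m}},\quad n,m\ge0.$$

*Proof.* We use tori of revolution as barriers, because they have no characteristic points. Let $\rho(x,z)=\sqrt{(|x|-1)^2+z^2}$ and $\Omega_r=\{\rho<r\}$. On $\{0<\rho<1\}$ the function $\rho$ is smooth, and
$$|\nabla_H\rho|^2=\frac{(|x|-1)^2+|x|^2z^2/4}{\rho^2}\in(0,1].$$
Take $\eta\in C_c^\infty((0,1);[0,1])$ equal to $1$ on $[\frac14,\frac12]$. Put $V=\eta(\rho)\nabla_H\rho/|\nabla_H\rho|$ and $\Lambda=1+\sup|\operatorname{div}_HV|$.

Let $(E,G)$ be a nontrivial $h$-step with $E\cap\Omega_r=\emptyset$, where $\frac14+\Lambda h\le r\le\frac12$. Since $|\nabla_H\rho|\le1$, we have $d_E\ge\Lambda h$ on $\Omega_{r-\Lambda h}$. Lemma 5.1, with $U=\Omega_1$, gives $|G\cap\Omega_{r-\Lambda h}|=0$. Hence $\overline G\cap\Omega_{r-\Lambda h}=\emptyset$. This implication also holds for trivial steps.

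Now let $m\ge1$. After a dilation and a left translation, we may assume that $mh=1/(4\Lambda)$ and $\rho(p)=0$. If $G^n$ missed $\Omega_{1/2}$, then by iteration $\overline{G^{n+m}}$ would miss $\Omega_{1/4}$, which contains $p$. Therefore
$$\operatorname{dist}(p,G^n)\le\operatorname{diam}\Omega_{1/2}=2\sqrt\Lambda\,(\operatorname{diam}\Omega_{1/2})\sqrt{mh}.\qquad∎$$

We now use half-relaxed limits [BS], as is done for Euclidean minimizing movements in [CMP].

**Proposition 5.4 (consistency).** *Let $h_j\to0$, and let $(G_j^n)_{n\geq0}$ be $h_j$-chains with a common initial set $G^0$. Put $\mathcal T_j=\bigcup_n\overline{G_j^n}\times\{nh_j\}$. Let $A$ be the set of limits of points of $\mathcal T_j$ along subsequences $j\to\infty$. Then $A$ is a weak flow and $A_0=\overline{G^0}$.*

*Proof.* The set $A$ is closed. Lemma 5.3 gives $A_0=\overline{G^0}$. It also shows that for $(p,t)\in A$ and $0\le s<t$ there is a point of $A_s$ within distance $C\sqrt{t-s}$ of $p$. So if a function $\theta(t)$, restricted to $A$, has a local minimum at $(p,t)$ with $t>0$, then $\theta(s)\ge\theta(t)$ for $s<t$ close to $t$. Thus $\theta'(t)\le0$, which is condition (b) of Lemma 4.1 for $\chi_A$.

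For condition (a), let $\phi|_A$ have a local minimum at $(p_0,t_0)$, with $t_0>0$ and $\xi=\nabla_H\phi(p_0,t_0)\ne0$. We may assume that the minimum is strict on a compact neighbourhood $Q$. Along a subsequence, there are minimizers $(p_j,t_j)$ of $\phi$ on $\mathcal T_j\cap Q$ that converge to $(p_0,t_0)$. Write $t_j=n_jh_j$ and $E_j=G_j^{n_j-1}$.

Fix $\kappa>\mathcal F[\phi](p_0,t_0)/|\xi|$. By Lemma 5.2, $d_{E_j}(p_j)<\kappa h_j$ for large $j$. We choose a point $q_j\in\overline{E_j}$ as follows.

- If $\kappa\ge0$, take any $q_j\in\overline{E_j}$ within distance $\kappa h_j$ of $p_j$.
- If $\kappa<0$, take $q_j=p_j\,(\kappa h_j\xi/|\xi|,0)$. It lies in $E_j$ because $\operatorname{dist}(p_j,E_j^c)>|\kappa|h_j$.

In both cases $\phi(q_j,t_j)\le\phi(p_j,t_j)+\kappa|\xi|h_j+o(h_j)$. For large $j$ we have $(q_j,t_j-h_j)\in\mathcal T_j\cap Q$, so
$$0\le\phi(q_j,t_j-h_j)-\phi(p_j,t_j)\le h_j\big(\kappa|\xi|-\phi_t(p_0,t_0)\big)+o(h_j).$$
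Hence $\phi_t(p_0,t_0)\le\kappa|\xi|$. Letting $\kappa$ decrease to $\mathcal F[\phi](p_0,t_0)/|\xi|$ proves (a). Lemma 4.1 completes the proof. ∎

### Proof of Theorem B

(1) Take any sequence $h_j\to0$ and any corresponding discrete flows from $E$. Let $A$ and $B$ be the weak flows given by Proposition 5.4 for these flows and for their complements. Then
$$A_0=\overline E\subset\{u_0\ge0\},\qquad B_0=\overline{E^c}\subset\{u_0\le0\}.$$
For $\varepsilon>0$, apply Corollary 3.6 to the pair $A$, $\{u\le-\varepsilon\}$ and to the pair $\{u\ge\varepsilon\}$, $B$. This gives $A\subset\{u\ge0\}$ and $B\subset\{u\le0\}$. If (1) failed along the chosen sequence, compactness would give a point of $A\cap K_-$ or of $B\cap K_+$, which is impossible.

(2) By (1), $\chi_{E_h(t)}\to1$ on $\{u(\cdot,t)>0\}$ and $\chi_{E_h(t)}\to0$ on $\{u(\cdot,t)<0\}$. By Lemma 5.3, the sets $E_h(t)$ lie in a bounded set independent of $h$. Both claims follow by dominated convergence.

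(3) Choose $u_0$ so that $\{u=0\}$ is null. By Fubini's theorem and (2), for almost every $t'$ the sets $E_h(t')$ converge in $L^1$ to a limit that does not depend on the choice of minimizers. Fix $t>0$ and such a time $t'\in(t,t+1)$. For maximal or minimal discrete flows $E_h$ and $\widetilde E_{h'}$, estimate (1.3) gives
$$\limsup_{h,h'\to0}|E_h(t)\triangle\widetilde E_{h'}(t)|\le2C|t'-t|^{1/2}.$$
Letting $t'\downarrow t$ shows that these families are Cauchy in $L^1$ and have the same limit.

(4) For the first class we use the classical scaling argument (compare [BSS]). Take $u_0=\max(-d_E,-1)$, and write $\Delta_\lambda(p,t)=(\delta_\lambda p,\lambda^2t)$. The weak flows $\{u\ge0\}$ and $\Delta_\lambda\{u\le0\}$ have initial slices $\overline E$ and $(\operatorname{int}\delta_\lambda E)^c$. For $\lambda>1$ they are therefore disjoint, by Corollary 3.6. It follows that the uncountably many closed sets $\Delta_\lambda\{u=0\}$, $\lambda>0$, are pairwise disjoint. One of them must be null, and hence so is $\{u=0\}$.

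For the second class, let $v$ be the solution with initial value $v_0$. The function $v_0-c$ is admissible for $E$, and its solution is $v-c$. The disjoint sets $\{v=c\}$ have positive measure for at most countably many $c$. ∎

## 6. Proof of Theorem C

Let $u$ be the solution with $u_0=\max(-d_{E_0},-1)$. This function has the same sign as $\varphi(\cdot,0)$. We show that, for $t<T$,
$$\{\varphi<0\}\subset\{u<0\},\qquad\{\varphi>0\}\subset\{u>0\}.\tag{6.1}$$

*Step 1: a perturbation that is vertical near characteristic points.* The set $\Gamma_c=\Gamma\cap\{\nabla_H\varphi=0\}$ is compact. On it $\varphi_z\ne0$, because $D_p\varphi\ne0$. By a partition of unity, there is a smooth compactly supported field $W(p,t)\in\mathbb R^3$ such that
$$D_p\varphi\cdot W\ge2\mu>0\ \text{ on }\Gamma,\qquad W=(0,0,\operatorname{sign}\varphi_z)\ \text{ in a neighbourhood of }\Gamma_c.$$
For $L,\varepsilon>0$ put
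$$\sigma=\varepsilon e^{Lt},\qquad p'=p+\sigma W(p,t),\qquad\varphi^\varepsilon(p,t)=\varphi(p',t).$$
We claim that, for $L$ large and then $\varepsilon$ small,
$$\varphi^\varepsilon_t\ge\mathcal F[\varphi^\varepsilon]\qquad\text{on }\{\varphi^\varepsilon=0,\ \nabla_H\varphi^\varepsilon\ne0\}.\tag{6.2}$$

At such a point $(p',t)\in\Gamma$. In what follows $\sigma$ is small and $C$ does not depend on $L$ or $\varepsilon$. The chain rule gives
$$\varphi^\varepsilon_t(p,t)\ge\varphi_t(p',t)+(L\mu-C)\sigma.$$

If $(p',t)$ lies in a fixed small neighbourhood of $\Gamma_c$, then $p\mapsto p'$ is locally a vertical translation. The horizontal derivatives of $\varphi^\varepsilon$ at $(p,t)$ then equal those of $\varphi$ at $(p',t)$. On the rest of $\Gamma$, the quantity $|\nabla_H\varphi|$ is bounded below, and the first and second horizontal derivatives differ by $O(\sigma)$.

In both cases $\nabla_H\varphi(p',t)\ne0$ and
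$$\mathcal F[\varphi^\varepsilon](p,t)\le\mathcal F[\varphi](p',t)+C\sigma=\varphi_t(p',t)+C\sigma.$$
Choosing $L\ge2C/\mu$ proves (6.2).

*Step 2: $B^\varepsilon=\{\varphi^\varepsilon\le0\}$ is a weak flow.* Let $\phi|_{B^\varepsilon}$ have a local minimum at a point with $0<t<T$. At an interior point of $B^\varepsilon$ we have $\phi_t=0\le\mathcal F[\phi]$. At a boundary point, $D_p\varphi^\varepsilon\ne0$ and
$$(D_p\phi,\phi_t)=-\lambda(D_p\varphi^\varepsilon,\varphi^\varepsilon_t)\qquad\text{for some }\lambda\ge0.$$
If $\phi$ depends only on $t$, then $\lambda=0$ and $\phi_t=0$.

If $\nabla_H\phi\ne0$, then $\nabla_H\varphi^\varepsilon\ne0$. The form $D_p^2(\phi+\lambda\varphi^\varepsilon)$ is nonnegative on the tangent plane of $\{\varphi^\varepsilon(\cdot,t)=0\}$. Evaluating it on the horizontal tangent direction and using (6.2), we get
$$\mathcal F[\phi]\ge-\lambda\mathcal F[\varphi^\varepsilon]\ge-\lambda\varphi^\varepsilon_t=\phi_t.$$
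By Lemma 4.1, $B^\varepsilon$ is a weak flow.

*Step 3: conclusion.* For small $\varepsilon$, transversality of $W$ gives $\varphi^\varepsilon>0$ on $\{\varphi\ge0\}$. So $B^\varepsilon_0$ is disjoint from $\{u_0\ge0\}$, and Corollary 3.6 gives $u<0$ on $B^\varepsilon$ for $t<T$. Letting $\varepsilon\to0$ yields the first inclusion in (6.1). The same argument with $-\varphi,-W,-u$ yields the second; in that case it is the barrier that has a compact initial slice.

Fix $T'<T$. By Lemma 5.3, all the sets $E_h(t)$ with $t\le T'$ lie in one compact set $K$. By (6.1) and Theorem B(1), for every $\eta>0$ and all small $h$,
$$\{\varphi(\cdot,t)\ge\eta\}\subset E_h(t)\subset K\cap\{\varphi(\cdot,t)>-\eta\}\qquad(0\le t\le T').$$
Since $D_p\varphi\ne0$ on the compact set $\Gamma$, these inclusions give both asserted convergences, uniformly on $[0,T']$. ∎

**Example.** Theorem C applies to $\varphi=R^4-w$ for $T<R^2/\sqrt{12}$. The scheme started from the Korányi ball of radius $R$ therefore converges to the explicit evolution of [FLM], which has two characteristic points at every time before extinction.

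## References

[ATW] F. Almgren, J. E. Taylor, L. Wang, *Curvature-driven flows: a variational approach*, SIAM J. Control Optim. 31 (1993).

[BC] E. Baspinar, G. Citti, *Uniqueness of viscosity mean curvature flow solution in two sub-Riemannian structures*, arXiv:1610.06031.

[BFF] G. Bombardieri, M. Fogagnolo, V. Franceschi, *Mean-convex horizontal mean curvature flow in the Heisenberg group*, arXiv:2610.38929.

[BG] G. Barles, C. Georgelin, *A simple proof of convergence for an approximation scheme for computing motions by mean curvature*, SIAM J. Numer. Anal. 32 (1995).

[BS] G. Barles, P. E. Souganidis, *Convergence of approximation schemes for fully nonlinear second order equations*, Asymptotic Anal. 4 (1991).

[BSS] G. Barles, H. M. Soner, P. E. Souganidis, *Front propagation and phase field theory*, SIAM J. Control Optim. 31 (1993).

[CC] L. Capogna, G. Citti, *Generalized mean curvature flow in Carnot groups*, Comm. Partial Differential Equations 34 (2009).

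[CDPT] L. Capogna, D. Danielli, S. D. Pauls, J. T. Tyson, *An Introduction to the Heisenberg Group and the Sub-Riemannian Isoperimetric Problem*, Birkhäuser, 2007.

[CGG] Y.-G. Chen, Y. Giga, S. Goto, *Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations*, J. Differential Geom. 33 (1991).

[CIL] M. G. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992).

[CMP] A. Chambolle, M. Morini, M. Ponsiglione, *Nonlocal curvature flows*, Arch. Ration. Mech. Anal. 218 (2015).

[CNP] A. Cesaroni, M. Novaga, P. Pozzi, *A semi-discrete scheme for horizontal mean curvature flow in the Heisenberg group*, arXiv:2610.20054.

[DDR] N. Dirr, F. Dragoni, M. von Renesse, *Evolution by mean curvature flow in sub-Riemannian geometries: a stochastic approach*, arXiv:0812.3288.

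[DS] C. De Zan, P. Soravia, *On viscosity and equivalent notions of solutions for anisotropic geometric equations*, arXiv:1910.14635.

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[FLM] F. Ferrari, Q. Liu, J. J. Manfredi, *On the horizontal mean curvature flow for axisymmetric surfaces in the Heisenberg group*, Commun. Contemp. Math. 16 (2014); arXiv:1210.1086.

[I] T. Ilmanen, *The level-set flow on a manifold*, Proc. Sympos. Pure Math. 54, Part 1 (1993).

[LS] S. Luckhaus, T. Sturzenhecker, *Implicit time discretization for the mean curvature flow equation*, Calc. Var. Partial Differential Equations 3 (1995).

[V] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.

[W] C. Wang, *The comparison principle for viscosity solutions of fully nonlinear subelliptic equations in Carnot groups*, arXiv:math/0309078.
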